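# Non-power word maps on alternating groups miss only boundedly many conjugacy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $w$ be a nontrivial word that is not a proper power. We prove that every even permutation moving at least $C(w)$ points is a value of $w$ in the alternating group. For small cancellation words, and hence for almost all words, we prove that $w$ is surjective on all large alternating groups. We also answer two questions of Larsen and Shalev.

## 1. Introduction

For a word $w$ in the free group $F=F(x_1,\dots,x_d)$, let $w(G)$ be its set of values in a group $G$. Guralnick, Liebeck, O'Brien, Shalev and Tiep [GLOST] proved that $x^Ny^N$ is surjective on all nonabelian finite simple groups when $N=p^aq^b$. The same holds for the commutator [LOST].

The question behind these results is which words are surjective. Proper powers are not, and some other words fail on infinitely many groups $\mathrm{PSL}_2(q)$ [JLO]. A conjecture going back to Shalev and Larsen predicts that in large rank, being a proper power is the only obstruction (see [Lie, Conjecture 4.6] and [ST, §1]). For alternating groups it reads as follows.

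**Conjecture.** If $w\ne1$ is not a proper power, then $w(A_n)=A_n$ for all large $n$.

This was known for special families, notably products of two nontrivial words in disjoint variables [LS, Theorem 1.5]. For a general word and large $n$, the known results were much weaker.

* Larsen and Shalev proved that $|w(A_n)|\ge n^{-4-\varepsilon}|A_n|$, and that $w(A_n)$ contains some permutation with at most 23 cycles [LS, Theorems 1.9 and 1.3].
* Schneider and Thom proved that every permutation agrees with some value of $w$ outside $O(n^{1-c})$ points, where $c=c(w)>0$ [ST].

We prove the conjecture for every word up to boundedly many conjugacy classes, and in full for almost every word.

**Theorem A.** *Let $w\neq 1$ be a word that is not a proper power. There is a constant $C=C(w)$ such that, for every $n$, every element of $A_n$ moving at least $C$ points lies in $w(A_n)$. In particular, $|A_n\setminus w(A_n)|\le n^C$.*

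A cyclically reduced word $w$ of length $L$ *satisfies $C'(1/20)$* if the $2L$ cyclic rotations of $w$ and $w^{-1}$ are distinct and no two have a common prefix of length at least $L/20$. For $d\geq2$, the proportion of cyclically reduced words of length $L$ with this property tends to 1 as $L\to\infty$ [AO].

**Theorem B.** *If $w$ satisfies $C'(1/20)$, then $w(A_n)=A_n$ for all large $n$.*

Larsen and Shalev asked whether $|w(A_n)|\ge |A_n|/n$ for every $w\ne1$ and large $n$ [LS, Problem 1.10]. They also asked for the best constant in place of 23 [LS, Problem 1.4]. Theorem A answers both questions.

**Corollary C.** *Let $1\ne w=u^m$, where $m\geq 1$ and $u$ is not a proper power.*

1. *A permutation moving at least $C(u)$ points lies in $w(A_n)$ if and only if it is an $m$th power in $A_n$.*
2. *There is $c>0$ such that $|w(A_n)|\ge c\,\frac{\log n}{n}|A_n|$ for large $n$.*
3. *For large $n$, $w(A_n)$ contains a permutation with at most three cycles. Three cannot in general be replaced by two.*

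*Proof.* An $m$th root of a permutation moves at least as many points as the permutation does, so (1) follows from Theorem A. It applies whenever the support is large and all cycle lengths are prime to $2m$.

For (2), choose $0\le r<2m$ with $r\equiv n-2 \pmod{2m}$. Consider permutations with $r$ fixed points and two further cycles, of lengths $1<a<b$ with $a\equiv b\equiv1\pmod{2m}$. There are $\sum n!/(ab\,r!)\gg n!\log n/n$ of them.

For (3), the Chinese remainder theorem writes each large even $n$ as a sum of two positive integers prime to $2m$. For odd $n$, add a fixed point. If $n$ is an odd multiple of 3, no cube in $A_n$ has fewer than three cycles. ∎

We do not settle the bounded-support classes for arbitrary words, and we do not treat groups of Lie type.

The proof of Theorem A has two parts. Permutations with a long cycle are obtained by an elementary absorption argument (§3). Permutations with many $k$-cycles require finite actions of $F/\langle\!\langle w^k\rangle\!\rangle$ of exactly prescribed degree. Subgroup separability, due to Linton [Lin], provides many actions but does not control their degrees. We obtain the missing degrees from cosets of Sylow subgroups (§5), and then correct the unwanted cycles by surgery (§6).

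## 2. Reduction to two propositions

Groups act on the right, and all $F$-sets are finite. Cycle types are written additively, with $[j]$ denoting a $j$-cycle, and $|\mu|$ is the number of points of a type $\mu$.

We may assume that $w$ is cyclically reduced and involves all $d\ge2$ letters. The word $w(x_1^2,\dots,x_d^2)$ is again not a proper power, since a rotational symmetry of it permutes its syllables and gives one of $w$. Its values in $S_n$ are values of $w$ in $A_n$. In §§2–6 we replace $w$ by this word. Thus every letter occurs at least twice, $w$ is an even permutation of every $F$-set, and it suffices to find values in $S_n$.

Let $\mathcal S$ be the set of cycle types of $w$ on $F$-sets. It contains $[1]$ and is closed under addition.

**Proposition 2.1.** *For every type $\mu$, the set $\mathcal S$ contains all even types $\mu+[a]$ and $\mu+[a]+[b]$ with $a,b$ sufficiently large.*

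**Proposition 2.2.** *For every type $\mu$ and every $k\ge2$, the set $\mathcal S$ contains all even types $\mu+m[k]$ with $m$ sufficiently large.*

*Proof of Theorem A.* Call a type *bad* if it is even and not in $\mathcal S$. Removing a summand in $\mathcal S$ from a bad type leaves a bad type. By the propositions, we can choose $m_j\ge1$ with $m_j[j]\in\mathcal S$. We can also choose $a_0$ such that $[a]\in\mathcal S$ for odd $a\ge a_0$, and $[a]+[b]\in\mathcal S$ for even $a,b\ge a_0$.

Suppose there are infinitely many bad types without fixed points. If their cycle lengths are bounded, then some $[k]$ has unbounded multiplicity. Remove copies of $m_j[j]$ for $j\ne k$. We obtain bad types $\mu+m[k]$ with $\mu$ in a finite set and $m$ unbounded, contrary to Proposition 2.2.

Otherwise, along a sequence, the longest cycle $[a]$ has $a\to\infty$. From the other cycles remove odd-length cycles of length at least $a_0$, pairs of even-length cycles of length at least $a_0$, and copies of $m_j[j]$ with $j<a_0$. This leaves bad types $\mu+[a]$ or $\mu+[a]+[b]$, with $\mu$ in a finite set. Pass to a subsequence on which $\mu$ is constant and $b$ is absent, constant, or tends to infinity. Each case contradicts Proposition 2.1. ∎

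Write $w=s_1\cdots s_L$, where $s_i$ is a letter raised to the power $\epsilon_i=\pm1$. We view each cycle of $w$ on an $F$-set as a closed path in the Schreier graph, called a *$w$-cycle*. An edge labelled $x$ is traversed exactly once at each position $i$ with $s_i=x^{\pm1}$. These traversals are its *strands*.

Since $w$ is neither a proper power nor conjugate to $w^{-1}$, the $2L$ rotations of $w^{\pm1}$ are distinct. Hence:

**(R)** Two $w$-cycles that share a path of length $L$, in either direction, coincide.

## 3. Long cycles

To *switch* two edges with the same label is to exchange their terminal vertices. For each position of that label, this cuts the two strands and reconnects them crosswise.

The *pattern* of a set of edges records their labels and the cyclic sequences in which their strands occur along the $w$-cycles.

**Lemma 3.1.** *For any finite collection of patterns there is a nonempty $F$-set $R$ with the following property. Let $E$ be a set of edges, with one of these patterns, in an $F$-set $\Omega$. Then suitable switches among the edges of $E$ and $R$ turn the $w$-cycles of $R$ and those meeting $E$ into at most two $w$-cycles. All other $w$-cycles are unchanged.*

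*Proof.* By M. Hall's theorem, $F$ has a finite quotient in which the cosets $\langle w\rangle s_1\cdots s_i$, $0\le i<L$, are distinct. In its Cayley graph $B$, every $w$-cycle is an embedded circle. By (R), distinct $w$-cycles have distinct edge sets.

*A model.* For each $w$-cycle $c$ of $B$, take an oriented circle $T_c=\mathbb R/\mathbb Z$. A *virtual edge* over an edge $e$ of $B$ is a choice of one point on $T_c$ for each $c$ through $e$. These points serve as its strands, so switching virtual edges makes sense. We always choose new points.

First switch each edge of $E$ with a virtual edge having the same label. Each circle formed from the $T_c$ and the $w$-cycles meeting $E$ now contains an arc of some $T_c$.

Suppose there are at least three such circles. In three distinct ones, choose short arcs $J_j\subset T_{c_j}$, for $j=1,2,3$. Let $e_j$ be an edge traversed by $c_j$ at position 1. For each other strand of $e_j$, choose a short arc on the corresponding $T_c$. Take all these arcs disjoint and free of earlier points. Thus each position of the letter in question has its own three arcs.

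Make two switches between virtual edges over $e_1,e_2$, and two between virtual edges over $e_2,e_3$, placing the strands on the chosen arcs. We can choose the order of these four switches along the arcs separately for each position. At position 1 use the order
$$(12),\ (23),\ (12),\ (23).$$
At every other position use $(12),(12),(23),(23)$.

The first product is a 3-cycle and the second is the identity. So the three chosen circles merge, and the other positions do not change the number of circles. Repeat until at most two circles remain.

*Realizing the model.* Only finitely many virtual edges were used, for all the patterns together. It suffices to find a cover $R\to B$ with one $w$-cycle over each $c$, in which actual edges approximate these virtual edges.

For an integer function $f$ on the edges of $B$, let $\delta_c(f)$ be its signed sum along $c$. The linear forms $\delta_c$ are nonzero and pairwise nonproportional. Their reciprocals have different poles, so they are linearly independent. Given $r$, we can therefore choose $f$ such that all $\delta_c(f)$ are nonzero and
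$$\sum_c \frac{n_c}{\delta_c(f)}\ne0\qquad\text{for all integers $n_c$ with }0<\max|n_c|\le r. \tag{1}$$
Choose a prime $m>r$ modulo which these statements remain true.

Let $R=B\times\mathbb Z/m$, where crossing $e$ adds $f(e)$ to the second coordinate. Over $c$ there is one $w$-cycle, which makes $m$ laps. Parametrize it by $T_c$ at constant speed. The lift of $e$ with initial coordinate $t$ is crossed in lap $(t-t_{e,c})\delta_c(f)^{-1}\bmod m$, for a constant $t_{e,c}$. Up to an error of $1/m$, its strands are therefore at
$$\left(\frac{(t-t_{e,c})\delta_c(f)^{-1}\bmod m}{m}\right)_{c\ni e}\in\prod_{c\ni e}T_c .$$
By (1), the uniform measure on these points has vanishing Fourier coefficients for $0<\max|n_c|\le r$. By Weyl's criterion, the points become dense as $r\to\infty$. For large $r$ we can thus realize all the virtual edges by distinct edges, with the same cyclic orders of strands. ∎

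*Proof of Proposition 2.1.* Call an edge *private* to a $w$-cycle if all its strands belong to that cycle.

We first build a graph containing a $w$-cycle with a private edge. Take an edge $e$ in the Cayley tree of $F$ and the lines through it that spell $\cdots www\cdots$, one for each strand. Cut each line off $L$ edges beyond $e$ on both sides. Distinct lines share fewer than $L$ edges, so the ends of these segments are distinct leaves of a finite tree.

Order the segments cyclically. Join the end of each to the start of the next by a new path of length at least $L$ that continues the spelling of $w$. This gives a $w$-cycle $[b]$ with private edge $e$. We can choose the parity of $b$.

Add a disjoint circle labelled $w^j$ for each summand $[j]$ of $\mu$. The edges define partial permutations. Complete them to permutations by adding a set $E$ of edges, obtaining an $F$-set $\Omega$. A $w$-cycle avoiding $E$ traverses one of the added circles or an entire joining path. By (R), the cycles avoiding $E$ are exactly the intended cycles $\mu+[b]$.

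Apply Lemma 3.1, with the same $R$, to $(\Omega,E)$ and to the pair obtained by adding a one-point $F$-set and one of its loops. Since $w$ is always even, its number of cycles is congruent modulo 2 to the number of points. In one of the two cases, the merged cycles therefore form a single cycle $[a]$. Every edge of $R$ is private to it.

We now have type $\mu+[a]+[b]$, with private edges in the last two cycles and either parity of $b$. Omitting $[b]$ from the construction gives $\mu+[a]$.

It remains to lengthen these cycles. Consider edge sets consisting of one private edge and a loop at each of $j$ added one-point $F$-sets, where $0\le j\le3$. They have finitely many patterns, so one set $R$ in Lemma 3.1 serves for all of them. If $|R|+j$ is even, parity forces the merged cycles to form a single cycle, which again has a private edge.

Thus we can repeatedly lengthen either cycle by either of two consecutive positive even numbers. Sums of these include all large even numbers. This proves the proposition. ∎

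## 4. Ordered cells and auxiliary actions

For §§4–6, fix $k\ge2$. Call a permutation *uniform* if all its cycles have length $k$. Put
$$\Gamma=F/\langle\!\langle w^k\rangle\!\rangle,\qquad G=F/\langle\!\langle w\rangle\!\rangle,\qquad N=\ker(\Gamma\to G),\qquad w_h=hwh^{-1}.$$
We use three known results.

* **(F1)** The torsion-free one-relator group $G$ is locally indicable [Br, Ho], and hence has a left-invariant total order [BH].
* **(F2)** No nonempty proper subword of $w$ is trivial in $G$ [We].
* **(F3)** Every finitely generated subgroup of $\Gamma$ is an intersection of subgroups of finite index [Lin, Corollary 1.6].

The cited corollary covers relators of primitivity rank different from 2, and $w^k$ has primitivity rank 1. It builds on [W2, HaW, KL].

Suppose $\Lambda\le\Gamma$ is finitely generated and $\psi$ is a homomorphism from $\Lambda$ to a finite group. Applying (F3) to $\ker\psi$ gives a finite quotient $\theta$ of $\Gamma$ such that $\psi$ factors through $\theta|_\Lambda$. We say that $\theta$ *detects* $\psi$. Finitely many such homomorphisms can be detected at once.

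Fix an order as in (F1). Inequalities between words refer to their images in $G$. For $c\in G$, the *cell $c$* is the loop labelled $w$ starting at $c$ in the Cayley graph of $G$. It is embedded, by (F2). The following use of the order is modelled on the bislim structures of Helfer and Wise [HeW].

Fix a letter $x$ and let $I=\{i:s_i=x^{\pm1}\}$, so $|I|\ge2$. Put $u_i=s_1\cdots s_{i-1}$ if $s_i=x$, and $u_i=s_1\cdots s_i$ if $s_i=x^{-1}$. The $x$-edges of the cell $c$ start at the distinct vertices $cu_i$.

The relation $uv^{-1}\ge1$ is a total order on $G$. So there are distinct $\alpha,\beta\in I$ with $u_\alpha u_i^{-1}\ge1\ge u_\beta u_i^{-1}$ for all $i\in I$. Set
$$A^+=\{u_\alpha u_i^{-1}:i\in I\},\qquad A^-=\{u_\beta u_i^{-1}:i\in I\},\qquad A=A^+\cup A^-.$$
The elements of $A$ have distinct images in $G$, and $A^+\cap A^-=\{1\}$.

The *top edge* of the cell $c$ is the $x$-edge starting at $cu_\alpha$. It lies only on the cells $ch$ with $h\in A^+$, all of which are $\ge c$. Likewise the *bottom edge*, starting at $cu_\beta$, lies only on cells $\le c$.

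A *labelling* assigns an element of a group to each edge of the Cayley graph. The *value* of a path is the product along it, with inverses for edges crossed backwards. If the value of every cell has order dividing $k$, the labelling defines a homomorphism on $N$.

**Lemma 4.1.** *Let $J\subseteq G$ be nonempty and convex for the order. Any labelling of the edges of the cells in $J$ by a finite group extends to all edges so that every cell outside $J$, read from any chosen vertex, has any prescribed value.*

*Proof.* By compactness, it suffices to satisfy finitely many prescriptions. Treat the cells above $J$ in increasing order, and then those below $J$ in decreasing order. At each step, the top edge (respectively the bottom edge) is still unlabelled and occurs once in the cell. Label the other new edges arbitrarily and solve for this one. ∎

In particular, for each $c\in G$ there is a homomorphism $\varphi_c:N\to\mathbb Z/k$ with $\varphi_c(w_h)=1$ if $h=c$ in $G$, and $\varphi_c(w_h)=0$ otherwise. Since the $w_h$ generate $N$, it is unique, and $\varphi_{gc}(gsg^{-1})=\varphi_c(s)$.

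**Lemma 4.2.** *Let $(t_h)_{h\in A}$ be uniform permutations of a finite set $Z$, and let $M\ge1$. There is a finite $\Gamma$-set $\Omega_Z\supseteq Z$ such that:*

* *$M$ divides $|\Omega_Z|$, and $w$ is uniform on $\Omega_Z$;*
* *$w_h$ acts on $Z$ as $t_h$, for each $h\in A$;*
* *the sets $Zh$, $h\in A$, are pairwise disjoint.*

*Proof.* For $h\in A$, the loop $w_h$ follows the cell $1$ to a vertex of the cell $h$, goes round that cell, and returns. Apply Lemma 4.1 with $J=\{1\}$. It shows that the $w_h$ can be sent to arbitrary elements of order dividing $k$ in any finite group. Free products of finite groups are residually finite, so $K=\langle w_h:h\in A\rangle\le\Gamma$ is the free product of the groups $\langle w_h\rangle\cong\mathbb Z/k$.

Thus $K$ acts on $Z$. By taking disjoint unions, we may assume that $Z=H\backslash K$. Uniformity implies that $H$ meets each conjugate of each free factor trivially. So $H$ is free of finite rank.

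By (F3), the closure of $H$ in the profinite completion $\widehat\Gamma$ is the free profinite group $\widehat H$, which is torsion-free. The conjugates of $w,\dots,w^{k-1}$ in $\widehat\Gamma$ form a compact set of nontrivial torsion elements. Hence some finite-index subgroup $H'\ge H$ of $\Gamma$ contains none of them.

Since $d\ge2$, there is a surjection $\Gamma\to G\to\mathbb Z/M$. It kills $H$, so we may take $H'$ inside its kernel.

Finally, let $r_1,r_2,\dots$ represent the cosets in $H\backslash K$. The finitely many elements $r_ihh'^{-1}r_j^{-1}$ with $(i,h)\ne(j,h')$ lie outside $H$; if $h\ne h'$, they even lie outside $N$. By (F3), we may assume that they lie outside $H'$. Take $\Omega_Z=H'\backslash\Gamma$. ∎

## 5. Actions of degree prime to $p$

Let $K^\pm=\langle w_h:h\in A^\pm\rangle\le\Gamma$. A finite $\Gamma$-set $\Omega$, together with subsets $Y^+,Y^-$, is *prepared* if the following hold, where $Y=Y^+\cup Y^-$.

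* **(P1)** $Y^\pm$ is invariant under $K^\pm$.
* **(P2)** $w$ is uniform on $\Omega\setminus Y$.
* **(P3)** The sets $Y$, $Y^+h$ for $1\ne h\in A^+$, and $Y^-h$ for $1\neq h\in A^-$ are pairwise disjoint.

Disjoint unions of prepared sets are prepared.

**Proposition 5.1.** *For every prime $p$ there is a prepared set of size prime to $p$.*

*Proof.* Let $D=\{u_iu_j^{-1}:i,j\in I\}$, and define finitely generated subgroups of $N$ by
$$\begin{aligned}
\Lambda&=\langle w_{ee'}:e,e'\in D\rangle,\\
\Lambda^+&=\langle w_{ee'}:e,e'\in D,\ e\ge1,\ ee'\ge1\rangle,\\
\Lambda^-&=\langle w_{ee'}:e,e'\in D,\ e\le1,\ ee'\le1\rangle.
\end{aligned}$$
Then $K^\pm\le\Lambda^\pm$. The loop $w_{ee'}$ lies in the union of the cells $1,e,ee'$. So $\Lambda^+$ is represented by loops in cells $\ge1$, and $\Lambda^-$ by loops in cells $\le1$.

Call a point of a $\Gamma$-set *$\pm$-pure* if every $\varphi_c$ with $c\ne1$ vanishes on its stabilizer in $\Lambda^\pm$. This property is constant on $\Lambda^\pm$-orbits.

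**Step 1: making every point $+$-pure or $-$-pure.**

Choose a prime $q\ne p$ with $q\equiv1\pmod k$, and $\zeta\in\mathbb F_q^\times$ of order $k$. Let $\rho_0,\rho_1$ be the affine maps of $\mathbb F_q$ with multiplier $\zeta$ and fixed points $0,1$. The commutator of a nontrivial power of $\rho_0$ and a nontrivial power of $\rho_1$ has order $q$.

Let $c>1>c'$. By Lemma 4.1, $\varphi_c$ is given by a labelling $f$ vanishing on all edges of cells $<c$. Likewise, $\varphi_{c'}$ is given by a labelling $f'$ vanishing on all edges of cells $>c'$. On each cell, one of $f,f'$ vanishes identically. So the labelling $\rho_0^f\rho_1^{f'}$ defines a homomorphism $\psi_{c,c'}$ on $N$. It equals $\rho_0^{\varphi_c}$ on $\Lambda^+$ and $\rho_1^{\varphi_{c'}}$ on $\Lambda^-$.

Only finitely many $\varphi_c$ are nonzero on $\Lambda$. Choose a finite quotient $\theta:\Gamma\to Q$ detecting, on $\Lambda$, these $\varphi_c$ and the corresponding $\psi_{c,c'}$.

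For any $p$-subgroup $P\le Q$, every point of $P\backslash Q$ is $+$-pure or $-$-pure. Otherwise some point is fixed by $s\in\Lambda^+$ and $s'\in\Lambda^-$ with $\varphi_c(s)\ne0\ne\varphi_{c'}(s')$, where $c>1>c'$. Then $\theta\langle s,s'\rangle$ is a $p$-group, but its quotient $\psi_{c,c'}\langle s,s'\rangle$ has an element of order $q$.

**Step 2: a finer quotient.**

Let $h\in A^+$ and $h'\in A^-$, not both 1, and put $g=hh'^{-1}>1$. Consider
$$K_1=K^+=\langle w_v:v\in A^+\rangle,\qquad K_2=gK^-g^{-1}=\langle w_v:v\in gA^-\rangle.$$
The indices $v$ satisfy $v\ge1$ for $K_1$ and $v\le g$ for $K_2$. Let $K_0$ be generated by those of the displayed generators with $1\le v\le g$. Since $gA^-\subseteq hD$ and $g^{-1}A^+\subseteq h'D$, we have
$$K_1,K_2\le\Lambda,\qquad K_0\le\Lambda^+,\qquad g^{-1}K_0g\le\Lambda^-. \tag{2}$$

Form the amalgam $Q_1*_{\theta(K_0)}Q_2$ of two copies of $Q$. Every product $r_1r_2$ with $r_i\in Q_i\setminus\theta(K_0)$ has infinite order. The amalgam is virtually free, hence subgroup separable. So it has a finite quotient $\Delta$ in which all these finitely many products have order divisible by $q$.

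We claim that there is a homomorphism $\chi:N\to\Delta$ which on $K_i$ is $\theta$ followed by $Q_i\to\Delta$, for $i=1,2$. Label each edge of a cell in the interval $[1,g]$ by the image in $\Delta$, through $Q_1$, of its letter. Note that $1\le h\le g$. Each displayed generator $w_v$ reaches the cell $v$ by a path within the cells $1$ and $h$. So the generators of $K_0$ already have the required values. The other generators go round distinct cells outside $[1,g]$, and Lemma 4.1 lets us prescribe their values. Give all remaining cells the value 1. This proves the claim.

Choose a finite quotient $\theta':\Gamma\to Q'$ through which $\theta$ factors and which detects $\chi|_\Lambda$ for every pair $(h,h')$. By the choice of $\Delta$:

> **(∗)** If $s\in K_1$, $s'\in K_2$ and $\theta'(ss')$ is a $p$-element, then $\theta(s)$ or $\theta(s')$ lies in $\theta(K_0)$.

**Step 3: the prepared set.**

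Let $P'$ be a Sylow $p$-subgroup of $Q'$, and let $P$ be its image in $Q$. Put $\Omega=P'\backslash Q'$, which has size prime to $p$. Write $y\mapsto\bar y$ for the map $\Omega\to P\backslash Q$.

Call a point *short* if its $w$-cycle has length less than $k$. Let $Y^\pm$ be the union of the $K^\pm$-orbits of the short points $z$ for which $\bar z$ is $\pm$-pure. Then (P1) holds, and Step 1 gives (P2). Each $y\in Y^\pm$ has a $\pm$-pure image. It is also fixed by some $s\in K^\pm$ with $\varphi_1(s)\ne0$, namely a conjugate of a nontrivial power of $w$.

Suppose (P3) fails. Then there are signs $\sigma,\tau$, distinct $h\in A^\sigma$ and $h'\in A^\tau$, and $y\in Y^\sigma$ such that $yg\in Y^\tau$, where $g=hh'^{-1}\ne1$ in $G$. The point $y$ is fixed by elements
$$s\in K^\sigma,\quad s'\in gK^\tau g^{-1},\qquad \varphi_1(s)\ne0,\quad\varphi_g(s')\ne0.$$

If $\sigma=\tau=+$, exchange the two points if necessary so that $g>1$. Then $gK^+g^{-1}\le\Lambda^+$, because $gA^+\subseteq hD$ consists of elements greater than 1. So $s'$ contradicts the $+$-purity of $\bar y$. The case $\sigma=\tau=-$ is symmetric.

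We may now assume $(\sigma,\tau)=(+,-)$. Since $ss'$ fixes $y$, statement (∗) applies. Recall that $\theta$ detects every $\varphi_c|_\Lambda$.

If $\theta(s')=\theta(t)$ with $t\in K_0$, then $t$ fixes $\bar y$ and $\varphi_g(t)\ne0$. By (2), this contradicts the $+$-purity of $\bar y$.

If $\theta(s)=\theta(t)$ with $t\in K_0$, then $g^{-1}tg$ fixes $\bar yg$, and $\varphi_{g^{-1}}(g^{-1}tg)=\varphi_1(t)\ne0$. By (2), this contradicts the $-$-purity of $\bar yg$. So (P3) holds. ∎

## 6. Surgery

We will change the action of $x$ so as to replace the cycles in $Y$ by prescribed ones. This also affects other cycles, and the next definition ensures that they still have length $k$.

A permutation $a$ of $T\sqcup Z$ is *transparent for $T$* if every uniform permutation of $T$ has a uniform extension $v$ to $T\sqcup Z$ such that $av$ and $a^{-1}v$ are uniform.

**Lemma 6.1.** *Suppose that $k$ divides $|T|$ and $|Z|$. Suppose that each point of $T$ lies in a $k$-cycle of $a$ containing no other point of $T$. Suppose that, for some $r$, the other cycles of $a$ are two $r$-cycles and at least $(k-2)r$ fixed points. Then $a$ is transparent for $T$.*

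*Proof.* Identify the cycles meeting $T$ with $T\times\mathbb Z/k$, so that $a$ shifts the second coordinate. Let $v$ act on the first coordinate by the given uniform permutation.

Identify the remaining points with $T'\times\mathbb Z/k$, so that $a$ acts by mutually inverse permutations on levels 0 and 1 and trivially on the other levels. Here let $v$ shift the level. On both parts, $v$ and $a^{\pm1}v$ are uniform. ∎

**Lemma 6.2.** *Let $Y=Y^+\cup Y^-$ be a nonempty finite set, with $|Y^+|=|Y^-|$ divisible by $k$. Let $g\in\mathrm{Sym}(Y)$ satisfy $g^k=1$, and let $\nu$ be a type of size $|Y|$ with the same sign as $g$. Then there exist:*

* *a finite set $Z$ and an extension of $g$ to $Y\sqcup Z$ that is uniform on $Z$;*
* *$a\in\mathrm{Sym}(Y^+\sqcup Z)$, transparent for $Y^+$;*
* *$b\in\mathrm{Sym}(Y^-\sqcup Z)$, transparent for $Y^-$;*

*such that $abg$ has type $\nu+m[k]$ for some $m$.*

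Here and below, permutations are extended by the identity where they are not defined.

*Proof.* We first find a permutation $c$ such that $cg$ has the required type, and then factor it.

Choose a large prime $q\equiv1\pmod k$ and $\zeta\in\mathbb F_q^\times$ of order $k$. The map $t\mapsto\zeta(t+1)$ has one fixed point $t_0$ and is uniform elsewhere. Since $(t_0+1)^k=t_0^k$, for large $q$ we have $t_0\notin\{-2,\dots,4\}$.

Identify $Y$ with $Y\times\{0\}\subset Y\times\mathbb F_q$, and put
$$(y,t)g=(yg,\zeta t),\qquad (y,t)c_1=(y,t+1).$$
Then $c_1g$ is a copy of $g|_Y$ on $Y\times\{t_0\}$ and is uniform elsewhere. Choose an even permutation $c_2$ of $Y\times\{t_0\}$ so that $c_2c_1g$ has type $\nu$ there. Put $c=c_2c_1$. It is even, and it agrees with $c_1$ off level $t_0$.

For each $y\in Y$, define cycles by the following table. Each occurrence of $\mathbf f$ or $\mathbf f'$ is a separate list of $k-2$ new points, which $c$ fixes.

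| | cycle of $a_1$ | cycle of $b_1$ |
|---|---|---|
| $y\in Y^+\setminus Y^-$ | $\big(y,\ \mathbf f,\ (y,-1)\big)$ | none |
| $y\in Y^-\setminus Y^+$ | none | $\big(y,\ (y,1),\ \mathbf f'\big)$ |
| $y\in Y^+\cap Y^-$ | $\big(y,\ \mathbf f,\ (y,2)\big)$ | $\big(y,\ (y,3),\ \mathbf f'\big)$ |

Let $U=\mathrm{supp}(a_1)\setminus Y$ and $V=\mathrm{supp}(b_1)\setminus Y$. These sets are disjoint and have equal size. Let $W=(Y\times\mathbb F_q)\setminus(Y\cup U\cup V)$.

The even permutation $c'=a_1^{-1}cb_1^{-1}$ fixes $Y$ pointwise. Write $t$ for $(y,t)$, and use a bar for a reversed list. In the three cases, $c'$ passes through $U\cup V$ as follows:
$$\begin{aligned}
&-2\to[-1,\bar{\mathbf f}]\to1;\\
&-1\to[\bar{\mathbf f}',1]\to2;\\
&-1\to[\bar{\mathbf f}',3]\to4\quad\text{and}\quad1\to[2,\bar{\mathbf f}]\to1.
\end{aligned}$$
Each bracketed run lies wholly in $U$ or wholly in $V$, and its neighbours lie in $W$. Deleting the runs gives a permutation $c_0$ of $W$. It is even, because $|U|+|V|$ is even.

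Every even permutation is a product of two full cycles [Be]. So write $c_0=a_0b_0$, with $a_0,b_0$ both $|W|$-cycles. For each run in $V$ following a point $z\in W$, insert it into $a_0$ just after $z$. For each run in $U$ following $z\in W$, insert it into $b_0$ just after $za_0$.

This gives a cycle $a_2$ on $W\cup V$ and a cycle $b_2$ on $W\cup U$, of the same length $r$, with $a_2b_2=c'$. Take an $r$-cycle $\gamma$ on new points and set
$$a=a_1a_2\gamma,\qquad b=\gamma^{-1}b_2b_1.$$
In each product the three factors have disjoint supports, and $ab=c$.

Finally, add at least $(k-2)r$ points fixed by $a$ and $b$, so that the number of points outside $Y\times\mathbb F_q$ is divisible by $k$. Let $g$ act uniformly on all points outside $Y\times\mathbb F_q$. Then $abg$ has the required type, and Lemma 6.1 gives transparency. ∎

*Proof of Proposition 2.2.* For $n\ge|\mu|$ with $n\equiv|\mu|\pmod k$, let $\lambda_n$ be the type of size $n$ obtained by adding $k$-cycles to $\mu$. By Lemma 4.2, there is a multiple $M$ of $2k$ with $(M/k)[k]\in\mathcal S$.

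Fix $n$ such that $\lambda_n$ is even. It suffices to find one $n'\equiv n\pmod M$ with $\lambda_{n'}\in\mathcal S$. Indeed, there are finitely many residue classes, and we can add copies of $(M/k)[k]$.

Apply Proposition 5.1 to the primes dividing $M$. The sizes of the resulting sets generate $\mathbb Z/M$. A disjoint union of copies of them is therefore a prepared set $\Omega$ with $|\Omega|\equiv n\pmod M$.

By (P2) and (P3), $w_h$ is uniform on $Y^\pm$ for $1\ne h\in A^\pm$. In particular, $k$ divides $|Y^\pm|$. Lemma 4.2 with $|Z|=k$ supplies prepared sets of size divisible by $M$ with $(|Y^+|,|Y^-|)=(k,0)$ or $(0,k)$. Adding these, we may assume that $|Y^+|=|Y^-|>|\mu|$.

Put $\nu=\lambda_{|Y|}$. Adding the same number of $k$-cycles to $\nu$ and to the type of $w|_Y$ gives $\lambda_{|\Omega|}$ and the type of $w|_\Omega$. Both of these are even. So $\nu$ and $w|_Y$ have the same sign.

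Assume that $\alpha<\beta$; otherwise exchange the roles of $(+,\alpha)$ and $(-,\beta)$ below. Apply Lemma 6.2 with $g=w|_Y$, obtaining $Z,a,b$ and a uniform action of $w$ on $Z$. Put $X=Y\sqcup Z$ and $X^\pm=Y^\pm\sqcup Z$. By transparency, we can define uniform actions of the other $w_h$ on $Z$ so that
$$\begin{aligned}
a^{\pm1}w_h&\text{ is uniform on }X^+&&(1\ne h\in A^+),\\
b^{\pm1}w_h&\text{ is uniform on }X^-&&(1\ne h\in A^-).
\end{aligned}\tag{3}$$
Realize these actions in a set $\Omega_Z$ as in Lemma 4.2, with $M$ dividing $|\Omega_Z|$. In $\Omega\sqcup\Omega_Z$, the sets
$$X,\qquad X^+h\ \ (1\ne h\in A^+),\qquad X^-h\ \ (1\ne h\in A^-) \tag{4}$$
are disjoint and $w$-invariant, and $w$ is uniform outside them.

Now replace the action of $x$ by $\pi x$, where
$$\pi=(u_\alpha^{-1}a^{\epsilon_\alpha}u_\alpha)(u_\beta^{-1}b^{\epsilon_\beta}u_\beta).$$
All words here are evaluated in the old action. The two factors have disjoint supports, since $X^+u_\alpha u_\beta^{-1}$ is disjoint from $X$. The new value of $w$ is
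$$w'=\Big(\prod_{i\in I}u_i\pi^{\epsilon_i}u_i^{-1}\Big)w,$$
with the product taken in increasing order of $i$. Its $i$th factor is
$$(h^{-1}a^{\epsilon_\alpha\epsilon_i}h)(h'^{-1}b^{\epsilon_\beta\epsilon_i}h'),\qquad h=u_\alpha u_i^{-1},\quad h'=u_\beta u_i^{-1}.$$
The two parts of this factor are supported in $X^+h$ and $X^-h'$.

Consequently $w'$ preserves each set in (4). On $X$ it equals $abw$, which has type $\nu+m[k]$. On $X^+h$ with $h\ne1$ it equals $h^{-1}(a^{\pm1}w_h)h$, which is uniform by (3). The same argument applies to $X^-h$. Elsewhere $w'=w$.

Thus $w'$ has type $\lambda_{n'}$, where $n'=|\Omega|+|\Omega_Z|\equiv n\pmod M$. This proves Proposition 2.2 and completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

Now let $w=s_1\cdots s_L$ satisfy $C'(1/20)$, and let $G=F/\langle\!\langle w\rangle\!\rangle$. Let $P<L/20$ be the greatest length of a common prefix of two distinct rotations of $w^{\pm1}$. If $P=0$, no letter is repeated and $w$ is surjective on every group. So assume $P\ge1$.

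We use two known facts.

* By Greendlinger's lemma [LyS, V.4.4], a nonempty reduced word that is trivial in $G$ contains a subword of a rotation of $w^{\pm1}$ of length greater than $17L/20$.
* The group $G$ is hyperbolic, and its quasiconvex subgroups are separable [W1, Ag, HaW].

**A finite graph.** Let $a,b$ be symbols. Take circles $C_i^a,C_i^b$ labelled $w$, for $i\in\mathbb Z/L$. On $C_i^a$, mark position $i$ with $a$ and position $i+\lfloor L/2\rfloor$ with $a^{-1}$. Mark $C_i^b$ likewise, using $b$. Identify $C_0^a$ with $C^b_{\lfloor L/4\rfloor}$, preserving positions. The resulting circle $C_*$ carries the marks $a,b,a^{-1},b^{-1}$ in cyclic order.

A mark $t$ at position $j$ gives its edge the *voltage* $t^{\epsilon_j}$. Around each marked edge, take the segment extending $P$ further edges on each side. Identify marked edges having the same letter and the same voltage, and fold their segments together as in the Cayley tree of $F$.

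Each resulting marked edge carries exactly one segment for every position of its letter. Two such segments share at most $P$ edges, so they form a tree in which their ends are distinct leaves. These trees are joined by the remaining arcs of the circles, each of length at least $3P-1>P$. Let $\Sigma$ be the component containing $C_*$. It is folded: at each vertex, each letter labels at most one incoming and one outgoing edge.

A reduced path in $\Sigma$ either contains a whole joining arc, or is a concatenation of at most two subpaths of circles. So a reduced path of length greater than $2P$ follows some circle for more than $P$ edges. By the definition of $P$, this gives:

> **(†)** If a path in $\Sigma$ spells a prefix of length greater than $2P$ of a rotation $r$ of $w^{\pm1}$, then it extends to a closed path in $\Sigma$ spelling $r$.

**Embedding it in a finite $G$-set.** Let $H$ be the image of $\pi_1(\Sigma)$ in $G$. No path between distinct vertices of $\Sigma$ has a label that is trivial in $G$, because Greendlinger's lemma and (†) would shorten a shortest such path. Hence $\Sigma$ embeds in the coset graph of $H$. Let $\widetilde\Sigma$ be its preimage in the Cayley graph of $G$; this is connected.

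We claim that $\widetilde\Sigma$ is convex. Otherwise there is a nontrivial geodesic $\gamma$ with its endpoints, but none of its edges, in $\widetilde\Sigma$. Let $\delta$ be a shortest path in $\widetilde\Sigma$ with the same endpoints.

The reduced path $\delta\gamma^{-1}$ contains a subpath of a relator loop of length greater than $17L/20$. At most $L/2$ of it lies in $\gamma$, so more than $2P$ of it lies in $\delta$. By (†), the whole relator loop lies in $\widetilde\Sigma$. The subpath therefore lies in $\delta$, which can then be shortened. This contradiction proves the claim.

Thus $H$ is quasiconvex, and hence separable. So $\Sigma$ embeds in the Schreier graph of a finite $G$-set $\Omega$.

**Realizing a cycle type.** Let $\sigma\in A_m$. It is a product of two $m$-cycles, so $\sigma=aba^{-1}b^{-1}$ for some $a,b\in S_m$. Let $F$ act on $\Omega\times\{1,\dots,m\}$, where marked edges act on the second coordinate by their voltages and other edges act trivially on it.

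Every strand through a marked edge belongs to one of our circles. The product of the voltages is therefore trivial around every $w$-cycle of $\Omega$ except $C_*$, where it is conjugate to $\sigma$. So $w$ has the cycle type of $\sigma$, with extra fixed points.

The sign of this action is a homomorphism $F\to S_2$ that kills $w$. Adding the corresponding two-point $F$-set makes all generators even. Hence the type of $\sigma$, padded with fixed points, occurs in $w(A_n)$ for all large $n$.

The set $w(A_n)$ is invariant under conjugation by $S_n$. By Theorem A, only finitely many types $\sigma$ need to be treated. Theorem B follows. ∎
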